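\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\DeclareMathOperator{\sn}{sn}
\DeclareMathOperator{\cn}{cn}
\DeclareMathOperator{\dn}{dn}
\newcommand{\K}{\mathbb K}
\newcommand{\E}{\mathcal E}
\newcommand{\vp}{\varphi}
\newcommand{\av}[1]{\left\langle #1\right\rangle}

\title[Conformal maxima of $\lambda_1$ on the Klein bottle]{The maximum of the least eigenvalue of the Laplacian in every conformal class on the Klein bottle}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{eigenvalue; Laplacian; Klein bottle; conformal class; harmonic map; integrable system}

\begin{document}

\begin{abstract}
We determine, in every conformal class on the Klein bottle, the maximum of the first eigenvalue of the Laplacian among metrics of given area, together with all the maximizing metrics. The class of the extremal metric $g_0$ of Jakobson, Nadirashvili and Polterovich divides the moduli space into two intervals. On one of them the maximizers form a circle of Liouville metrics. On the other they are two metrics of revolution exchanged by a reflection. The maximum is strictly monotone on each interval. The uniqueness theorem of El Soufi, Giacomini and Jazar and the global maximality of $g_0$ both follow.
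\end{abstract}

\maketitle

\section{Introduction and statement of main results}

For a Riemannian metric $g$ on a closed surface, let $\bar\lambda_1(g)$ be the product of the area and the first positive eigenvalue $\lambda_1(g)$ of the Laplacian. Its maximum is $8\pi$ on the sphere \cite{H}, $12\pi$ on the projective plane \cite{LY} and $8\pi^2/\sqrt3$ on the torus \cite{N}. On the Klein bottle $\K$, Jakobson, Nadirashvili and Polterovich \cite{JNP} found a metric of revolution $g_0$ which is extremal, that is, critical for $\bar\lambda_1$ under all deformations. El Soufi, Giacomini and Jazar \cite{EGJ} proved that there is no other extremal metric. Together with the existence of a maximizer and a study of its singularities \cite{N,G,CKM}, this shows that $g_0$ maximizes $\bar\lambda_1$.

A finer problem is to maximize $\bar\lambda_1$ in each conformal class. A maximizer always exists, possibly with conical points \cite{P}, but it can rarely be identified. On the torus, the classes in which the flat metric is maximal were treated in \cite{EIR}. For the other classes, Morozov \cite{Mo} constructed candidates and Mukherjee \cite{Mu} proved their maximality, by showing that a maximizer is invariant under a circle of translations. On the Klein bottle, Girouard \cite{G} bounded the conformal maximum at the two ends of the moduli space. To our knowledge, the literature gives its value only in the class of $g_0$. We find it here in all classes.

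As in \cite{EGJ}, let $g_a=dx^2+dy^2$ be the flat metric on the quotient $\K$ of $\mathbb R^2$ by $(x,y)\mapsto(x+\pi,-y)$ and $(x,y)\mapsto(x,y+a)$. The metrics $g_a$, $a>0$, represent all conformal classes. Set
$$\Lambda(a)=\sup\{\bar\lambda_1(g): g\text{ conformal to }g_a\},\qquad a_0=2K(1/2).$$
Here $K(k)$ and $E(k)$ are the complete elliptic integrals of modulus $k$, and we write $k'=\sqrt{1-k^2}$ for the complementary modulus.

\begin{theorem}\label{main}
For every $a>0$, the metrics conformal to $g_a$ with $\bar\lambda_1=\Lambda(a)$ are, up to dilatations, exactly the images of $V_ag_a$ under the isometries of $g_a$. The function $V_a$ and the value $\Lambda(a)$ are as follows.

\smallskip
\noindent{\rm(1)} Let $a>a_0$, and put $R(s)=s(s-1)(s-4)(s-\alpha)(s-\beta)$. There is a unique pair $1<\alpha<\beta<4$ with
$$\Big(\int_\alpha^\beta-2\int_0^1\Big)\frac{ds}{\sqrt R}=0,\qquad \Big(\int_\alpha^\beta-2\int_0^1\Big)\frac{s\,ds}{\sqrt R}=a,$$
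and $\kappa=\alpha+\beta-5$ is positive. Then $V_a=\kappa+2\vp_1(y)^2+8\vp_2(y)^2$, where
\begin{equation}\label{sys0}
\vp_1''=(1-\kappa-2\vp_1^2-8\vp_2^2)\vp_1,\qquad \vp_2''=(4-\kappa-2\vp_1^2-8\vp_2^2)\vp_2,
\end{equation}
$\vp_1(0)=\vp_2'(0)=0$, $\vp_1'(0)=\sqrt{\alpha-1}$ and $\vp_2(0)=\frac12\sqrt{4-\beta}$. Moreover,
$$\Lambda(a)=\pi\Big(\int_\alpha^\beta-2\int_0^1\Big)\frac{(5+\alpha+\beta-2s)\,s\,ds}{\sqrt R}.$$

\noindent{\rm(2)} Let $a\le a_0$. For $m\in[0,1)$ define $k,\lambda,\omega$ by
\begin{equation}\label{param}
kK(k)=\frac a{2\pi}\,m'K(m),\qquad \lambda=\frac{4K(k)}a,\qquad \omega=\frac{2K(m)}\pi .
\end{equation}
There is a unique $m$ such that $\omega<\lambda$ and
\begin{equation}\label{closing}
\int_0^\pi\frac{\lambda^2k'\sqrt{\lambda^2-\omega^2}}{\lambda^2-\omega^2\dn^2(\omega x,m)}\,dx=2\pi,
\end{equation}
and $m=0$ exactly when $a=a_0$. Then
\begin{align*}
V_a&=\omega^2\big(2\dn^2(\omega x,m)-1\big)+\lambda^2\big(2\dn^2(\lambda y+K(k),k)-1\big),\\
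\Lambda(a)&=\pi a\Big[\omega^2\Big(\frac{2E(m)}{K(m)}-1\Big)+\lambda^2\Big(\frac{2E(k)}{K(k)}-1\Big)\Big].
\end{align*}
\end{theorem}

Thus the maximizers of unit area form a circle if $a<a_0$, a point if $a=a_0$, and a pair of points if $a>a_0$. For $a<a_0$ they have no continuous symmetry, in contrast with the torus.

\begin{theorem}\label{mono}
The function $\Lambda$ is strictly increasing on $(0,a_0]$ and strictly decreasing on $[a_0,\infty)$. Up to isometries and dilatations, $V_{a_0}g_{a_0}$ coincides with $g_0$, and it is both the only global maximizer and the only extremal metric of $\bar\lambda_1$ on $\K$.
\end{theorem}

The last assertion recovers the theorem of \cite{EGJ} and the known maximality of $g_0$. No existence or regularity theorem for maximizers is needed.

\begin{remark}
Theorem \ref{main} concerns maximizers. We do not classify the metrics that are merely critical in their conformal class. These are not unique: for $a\le\pi$ the flat metric is one of them.
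\end{remark}

The metric $V_ag_a$ comes from a harmonic map into $\mathbb S^4$ or $\mathbb S^3$. System \eqref{sys0} with $\kappa=0$ is the one studied in \cite{JNP,EGJ}, and it describes conformal maps. Our maps are not conformal, so a M\"obius transformation of the sphere may increase their energy, as Morozov \cite{Mo} observed on tori. This obstructs the method of \cite{H,LY}. We use M\"obius transformations only to center some of the coordinates. The others are made to vanish on curves adapted to the given metric. This calls for a one-parameter family of test maps whose energy is greatest at the harmonic map, in the spirit of the min-max characterization of Karpukhin and Stern \cite{KS}.

Section 2 sets up this reduction. For $a>a_0$, the test maps are constructed in Section 3 and their M\"obius images are estimated in Section 4. Section 5 treats $a\le a_0$ and ends the proofs.

\section{Preliminaries: reduction of the problem}

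Let $\E(u)=\int_\K|du|^2\,dx\,dy$. For $\xi\in\mathbb R^{n+1}$ with $|\xi|<1$, consider the M\"obius transformation of $\mathbb S^n$
$$M_\xi(p)=\frac{\sqrt{1-|\xi|^2}\,p^\perp+p^\parallel+\xi}{1+\xi\cdot p},$$
where $p^\parallel$ and $p^\perp$ are the components of $p$ parallel and orthogonal to $\xi$. For $u:\K\to\mathbb S^n$,
\begin{equation}\label{rho}
\E(M_\xi u)=\int_\K\rho^2|du|^2\,dx\,dy,\qquad \rho^2=\frac{1-|\xi|^2}{(1+\xi\cdot u)^2}.
\end{equation}

Fix a metric $g$ conformal to $g_a$, and put $T=a/2$. Call a union of circles \emph{balanced} if it cuts $\K$ into two domains with the same first Dirichlet eigenvalue for $g$.

\begin{proposition}\label{red}
\begin{enumerate}
\item[(i)] For some $c\in(0,T)$, the circle $\{y=c\}$ is balanced.
\item[(ii)] After a translation in $x$, the set $\{x=0\}\cup\{x=\pi/2\}$ is balanced, and so is $\{x=\pm c\}$ for some $c\in(0,\pi/4]$.
\item[(iii)] Let $u:\K\to\mathbb S^n$ be Lipschitz, and let $H\subset\mathbb R^{n+1}$ be a coordinate subspace such that $u^{-1}(H)$ has measure zero. Suppose that each coordinate of $u$ orthogonal to $H$ vanishes on some balanced set. Then $\bar\lambda_1(g)\le\E(M_\xi u)$ for some $\xi\in H$. If this $\xi$ is zero, equality holds and $u$ is smooth, then $g$ is proportional to $|du|^2g_a$.
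\end{enumerate}
\end{proposition}

\begin{proof}
The circle $\{y=c\}$ cuts $\K$ into two M\"obius bands, and two vertical circles cut it into two cylinders. The Dirichlet eigenvalues of these domains vary continuously, and they tend to infinity as the width tends to zero. This gives (i). The difference between the eigenvalues of $\{t<x<t+\pi/2\}$ and of its complement changes sign under $t\mapsto t+\pi/2$, so it vanishes for some $t$. Translate so that $t=0$, and choose $c\in(0,\pi/2)$ as in (i). A further translation by $\pi/2$, if needed, gives (ii).

By the min-max principle, $\lambda_1(g)$ is at most the common eigenvalue of the two sides of a balanced set. Hence
\begin{equation}\label{ray}
\lambda_1(g)\int f^2\,dv_g\le\int|df|^2\,dx\,dy
\end{equation}
for every $f$ vanishing on such a set. For $\xi\in H$, the map $M_\xi$ multiplies the coordinates orthogonal to $H$ by $\rho$, so they still satisfy \eqref{ray}. The $H$-component of the $g$-mean of $M_\xi u$ extends continuously to the closed unit ball of $H$, as the identity on the boundary. As in \cite{H}, it therefore vanishes for some $\xi$. Then all coordinates of $M_\xi u$ satisfy \eqref{ray}, and we add these inequalities. In the case of equality with $\xi=0$, each coordinate of $u$ solves the eigenvalue equation away from the balanced sets. Since $|u|=1$, this gives $\lambda_1(g)\,g=|du|^2g_a$.
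\end{proof}

The matching lower bound comes from a standard observation. Suppose that $u$ is a harmonic map into a sphere, that $V=|du|^2>0$, and that $-\partial_x^2-\partial_y^2-V$ has exactly one negative eigenvalue on $\K$. Then $\lambda_1(Vg_a)=1$, so
\begin{equation}\label{low}
\bar\lambda_1(Vg_a)=\E(u).
\end{equation}

\section{Study of the dynamical system: case $a>a_0$}

A curve $\vp=(\vp_0,\vp_1,\vp_2):[0,T]\to\mathbb S^2$ with $\vp_1(0)=\vp_1(T)=0$ defines a map $u_\vp=(\vp_0,\vp_1e^{ix},\vp_2e^{2ix})$ from $\K$ to $\mathbb S^4$. Write
$$\sigma=\vp_2^2,\qquad N=\vp_1^2+4\vp_2^2,\qquad U=|\vp'|^2,\qquad V=N+U.$$
The energy of $u_\vp$ is $\E(\vp)=2\pi\int_0^TV\,dy$. Its Euler--Lagrange equations form the C.~Neumann system
\begin{equation}\label{sys}
\vp_k''=(k^2-V)\vp_k,\qquad k=0,1,2.
\end{equation}

\subsection{First integrals and separation of variables}
The vector $w=\vp\times\vp'$ satisfies $w'=(3\vp_1\vp_2,-4\vp_0\vp_2,\vp_0\vp_1)$, and
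$$\kappa=U-N,\qquad J=\sigma-\tfrac13w_0^2-\tfrac14w_1^2$$
are first integrals. Let $1<\alpha\le\beta<4$. We say that a solution has \emph{type} $(\alpha,\beta)$ if at some time
$$\vp=\tfrac12(\pm\sqrt{\nu_0},\,0,\,\sqrt{4-\nu_0}),\qquad \vp'=(0,\pm\sqrt{\nu_1-1},0),\qquad\{\nu_0,\nu_1\}=\{\alpha,\beta\}.$$
Then $\kappa=\alpha+\beta-5$ and $J=(4-\alpha)(4-\beta)/12>0$.

We use the classical elliptic coordinates $0\le\mu\le1\le\nu\le4$ (see \cite{Ms}, and \cite{EGJ} for $\kappa=0$):
$$\vp_0^2=\frac{\mu\nu}4,\qquad\vp_1^2=\frac{(1-\mu)(\nu-1)}3,\qquad\vp_2^2=\frac{(4-\mu)(4-\nu)}{12}.$$
In them $N=5-\mu-\nu$, and the two first integrals become
\begin{equation}\label{sep}
(\nu-\mu)^2\mu'^2=4R(\mu),\qquad(\nu-\mu)^2\nu'^2=4R(\nu).
\end{equation}
Thus $\mu$ oscillates in $[0,1]$ and $\nu$ in $[\alpha,\beta]$. In particular $\vp_2>0$. From $U=\alpha+\beta-\mu-\nu$, $J>0$ and $|w|^2=U$ we get
\begin{equation}\label{wb}
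U\le4,\qquad w_0^2\le3\sigma,\qquad w_1^2\le4\sigma,\qquad w_2^2\ge U-4\sigma=\vp_1^2+\kappa .
\end{equation}
If $\alpha=\beta$, then $\nu$ is constant and $\mu$ passes from $1$ to $0$ in time $a_0/4$. If $\alpha<\beta$, Cauchy's theorem in the upper half-plane gives
\begin{equation}\label{cauchy}
\int_\alpha^\beta\frac{s^i\,ds}{\sqrt R}=\Big(\int_0^1+\int_4^\infty\Big)\frac{s^i\,ds}{\sqrt R},\qquad i=0,1.
\end{equation}

Let $\vp^{\alpha,\beta}$ be the solution with the above data at $y=0$, with $\nu_0=\beta$ and both signs positive. Let $T(\alpha,\beta)$ be the first positive zero of its component $\vp_1$. Up to that time, $\mu$ goes from $1$ to $0$ and back, and $\vp_0$ changes sign once.

\subsection{The periodic solution}\label{per}
The functions
$$\Psi_i(\alpha,\beta)=\Big(\int_4^\infty-\int_0^1\Big)\frac{s^i\,ds}{\sqrt R},\qquad i=0,1,$$
are smooth and symmetric on $(1,4)^2$. By \eqref{cauchy}, the equations in Theorem \ref{main}(1) read $\Psi_0=0$, $\Psi_1=a$. By \eqref{sep}, $\Psi_0=0$ means that $\nu$ first reaches $\alpha$ at time $T(\alpha,\beta)$, and in that case $\Psi_1=2T(\alpha,\beta)$.

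Both partial derivatives of $\Psi_0$ are positive, and $\Psi_0\to+\infty$ as $\beta\to4$. The substitution $s\mapsto4/s$ preserves $|ds|/\sqrt{s(s-1)(s-4)}$. When $\alpha+\beta\le5$ and $0<s<1$, it increases $(s-\alpha)(s-\beta)$. Hence
\begin{equation}\label{kpos}
\Psi_0\ge0\quad\Longrightarrow\quad\kappa>0 .
\end{equation}
So $\{\Psi_0=0\}$ is the graph of a decreasing involution of $(1,4)$. Differentiating under the integral sign, we find along this graph
$$d\Psi_1=\alpha\,\partial_\alpha\Psi_0\,d\alpha+\beta\,\partial_\beta\Psi_0\,d\beta=(\alpha-\beta)\,\partial_\alpha\Psi_0\,d\alpha .$$
Where the graph meets the diagonal, $\Psi_1=a_0$. As $\alpha\to1$, we have $\Psi_1=\Psi_1-2\Psi_0\ge\int_0^1ds/\sqrt R\to\infty$. Therefore the equations have exactly one solution $\alpha_a<\beta_a$.

Let $\vp^*$ be the corresponding curve and $\E^*=\E(\vp^*)$. At both ends, $\vp^*$ satisfies $\vp_1=\vp_0'=\vp_2'=0$. Thus $u_{\vp^*}$ is a smooth harmonic map, with energy density $V_a$. Even Fourier modes in $x$ carry Neumann conditions on $[0,T]$, and odd modes carry Dirichlet conditions. Since $\vp_1^*$ and $\vp_2^*$ are positive in $(0,T)$ and $\vp_0^*$ has one zero, Sturm's theorem shows that there is exactly one negative eigenvalue. By \eqref{low}, $\bar\lambda_1(V_ag_a)=\E^*$. Since $V=5+\alpha+\beta-2\mu-2\nu$, equations \eqref{sep} show that $\E^*$ is the expression in Theorem \ref{main}(1).

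Let $c_0$ be the zero of $\vp_0^*$. As $\nu$ is decreasing, \eqref{sep} gives $c_0>T/2$. We now construct test curves whose first component vanishes at other points.

\subsection{Test curves with a zero in $[T/2,c_0)$}

\begin{proposition}\label{inner}
For each $c\in[T/2,c_0)$ there is a curve with $\vp_0(c)=0$ and $\E(\vp)<\E^*$ of the following kind. It is either a solution $\vp^{\alpha,\beta}$ with $T(\alpha,\beta)=T$, $\kappa>0$ and $\vp_2'(T)>0$, or a $C^1$ limit of such solutions.
\end{proposition}

\begin{proof}
Consider the region $\alpha<\beta$, $\Psi_0>0$, where $\kappa>0$ by \eqref{kpos}. At time $T(\alpha,\beta)$, the coordinate $\nu$ is still decreasing and has a value $\gamma\in(\alpha,\beta)$. In particular $\vp_2'>0$ at that time. Put
$$\Phi_i=\Big(\int_\gamma^\beta-2\int_0^1\Big)\frac{s^i\,ds}{\sqrt R}=\Big(\int_4^\infty-\int_0^1-\int_\alpha^\gamma\Big)\frac{s^i\,ds}{\sqrt R}.$$
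Then $\Phi_0=0$ and $\Phi_1=2T(\alpha,\beta)$. The first expression gives $\partial_\alpha\Phi_0>0>\partial_\gamma\Phi_0$, and the second gives $\partial_\beta\Phi_0>0$. On $\{\Phi_0=0\}$ we obtain, as above,
\begin{align*}
d\Phi_1&=(\alpha-\gamma)\,\partial_\alpha\Phi_0\,d\alpha+(\beta-\gamma)\,\partial_\beta\Phi_0\,d\beta\\
&=(\beta-\alpha)\,\partial_\beta\Phi_0\,d\beta+(\gamma-\alpha)\,\partial_\gamma\Phi_0\,d\gamma .
\end{align*}
Fix $\beta\in(\beta_a,4)$. As $\alpha$ crosses the region, $\Phi_1$ decreases from a value greater than $a$ to $a_0$. So exactly one $\alpha$ gives $\Phi_1=a$. This defines a family of solutions issuing from $\vp^*$, along which $\alpha$ and $\gamma$ increase with $\beta$.

The first variation of $\E$ along the family is $4\pi\,\vp'(T)\cdot d\vp(T)$. It has the sign of $\nu'(T)\,d\gamma$, so $\E$ decreases strictly. As $\beta\to4$, the curves converge to a solution with $\vp_2\equiv0$, which runs symmetrically along half a great circle. The zero of $\vp_0$ therefore moves continuously from $c_0$ to $T/2$.
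\end{proof}

\subsection{Test curves with a zero beyond $c_0$}
A \emph{broken solution} with break $c$ is a continuous curve with these properties:
\begin{itemize}
\item it is a solution of type $(\alpha_+,\beta_+)$ on $[0,c]$ and of type $(\alpha_-,\beta_-)$ on $[c,T]$, with $\alpha_\pm<\beta_\pm$;
\item $\vp_1$ vanishes at both ends, $\nu(0)=\beta_+$ and $\nu(T)=\alpha_-$;
\item $\vp_1$ and $\vp_2$ are $C^1$ and positive on $(0,T)$, while $\vp_0>0$ on $[0,c)$ and $\vp_0<0$ on $(c,T]$.
\end{itemize}
The subscripts $+$ and $-$ always refer to $[0,c]$ and $[c,T]$. The curve $\vp^*$ is a broken solution with break $c_0$.

By \eqref{cauchy}, $\nu$ does not reach its other turning point on either piece. Hence $\nu'<0$ on $(0,T)$ and $w_0(c)>0$. If $\kappa_+=\kappa_-$, the curve is smooth, so it equals $\vp^*$. Since $V\le8$ when $\kappa\ge0$, Sturm comparison for $\vp_0$ gives
\begin{equation}\label{len}
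T-c\ge\pi/6\qquad\text{if }\kappa_-\ge0.
\end{equation}

\begin{lemma}\label{kap}
If a broken solution has $\kappa_-\le\kappa_+$, then $\kappa_-<7/4$.
\end{lemma}

\begin{proof}
Suppose that $\kappa_\pm\ge7/4$. On each piece write $2\nu=\alpha+\beta\pm(\beta-\alpha)\cos\vartheta$, with $\vartheta=0$ at the outer endpoint. Then $|d\vartheta|=\sqrt{\nu(\nu-1)(4-\nu)}\,|d\mu|/\sqrt{R(\mu)}$, and the first square root is less than $2.47$. On $[0,1]$ we have $(\alpha-s)(\beta-s)\ge(1+\kappa-s)(4-s)$, and $(4-s)^{-1}(1+\kappa-s)^{-1/2}$ is convex. Thus
$$\vartheta(c)\le2.47\cdot\frac\pi2\Big(\frac1{4\sqrt{1+\kappa}}+\frac1{3\sqrt\kappa}\Big)\le 2.47\cdot0.403\cdot\frac\pi2<\frac\pi2 .$$
It follows that $\alpha_++\beta_+<2\nu(c)<\alpha_-+\beta_-$, a contradiction.
\end{proof}

\begin{proposition}\label{outer}
There is $c_1\in(c_0,T)$ such that each $c\in(c_0,c_1]$ is the break of a broken solution with $0\le\kappa_-<\kappa_+$ and $\E<\E^*$, and such that $\kappa_-=0$ for $c=c_1$.
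\end{proposition}

\begin{proof}
Let $e(c)$ be the minimum of $\E$ over curves with $\vp_1(0)=\vp_1(T)=\vp_0(c)=0$. If $\vp$ is a broken solution with break $c$ and $\tilde\vp$ is a competitor, then
$$\E(\tilde\vp)-\E(\vp)=2\pi\sum_k\int_0^T\big(\tilde\vp_k'^2+(k^2-V)\tilde\vp_k^2\big)\,dy\ge0,$$
because the $\vp_k$ are ground states of these quadratic forms (on each piece, for $k=0$). Equality forces $\tilde\vp_k=t_k\vp_k$ on each piece, with $\sum(t_k^2-1)\vp_k^2=0$. Evaluating this relation and its derivative at $c$, where $w_0\ne0$, gives $t_k^2=1$. So $\vp$ is the unique minimizer, up to signs.

Minimizers for nearby breaks, with signs chosen as for $\vp$, solve \eqref{sys} on both pieces with the natural boundary conditions. By uniqueness and compactness they are $C^1$ close to $\vp$ on each piece, so they are broken solutions. Hence the set of breaks is open, and the broken solution depends continuously on its break. Rescaling the two pieces gives
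$$e'(c)=2\pi(\kappa_--\kappa_+).$$
Let $\mathcal I$ be the component of $c_0$ in the set of breaks. On $\mathcal I$, the derivative $e'$ vanishes only at $c_0$. By Proposition \ref{inner}, $e'>0$ to the left of $c_0$.

Next, the map $(\alpha,\beta)\mapsto\big(T(\alpha,\beta),\nu'(T(\alpha,\beta))\big)$ is a local diffeomorphism at $(\alpha_a,\beta_a)$. Indeed, $\nu$ has a nondegenerate minimum at $\alpha$, so the second component is $\Psi_0$ times a nonvanishing function. The first component has nonzero derivative along $\{\Psi_0=0\}$. Now modify $\vp^{\alpha,\beta}$ by multiplying $\vp_0'$ by $1-\varepsilon$ at the zero of $\vp_0$, and continuing by \eqref{sys}. For small $\varepsilon>0$, the implicit function theorem yields broken solutions near $\vp^*$ with $\kappa_-<\kappa_+$. Their breaks must lie to the right of $c_0$. Thus $e'<0$ on $\mathcal I\cap(c_0,T)$.

Suppose that $\kappa_->0$ on this whole interval, and take a limit of the broken solutions as $c\to\sup\mathcal I$. By \eqref{len}, neither piece collapses. In the limit, $0\le\kappa_-\le7/4$ gives $\alpha_-<4$ and $\beta_->1$. So neither $\vp_2$ nor $\vp_1$ vanishes identically, which implies $\beta_+<4$ and $\alpha_+>1$. Since
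$$J_--J_+=\tfrac14\sigma(c)(\kappa_+-\kappa_-)\ge0,$$
we also have $\beta_-<4$, and then $\alpha_-\ge5-\beta_->1$. If $\alpha=\beta$ on one piece, then $\nu'(c)=0$, so $\alpha=\beta$ on both pieces and $a=a_0$, which is excluded. The limit is therefore a broken solution, contradicting openness. We take for $c_1$ the first zero of $\kappa_-$.
\end{proof}

\section{Energy of the M\"obius images: case $a>a_0$}

Write $\xi_0$ for the first coordinate of $\xi\in\mathbb R^5$. The aim of this section is the following estimate.

\begin{proposition}\label{mob}
Let $\vp$ be $\vp^*$ or one of the curves of Propositions \ref{inner} and \ref{outer}. Then $\E(M_\xi u_\vp)\le\E(\vp)$ whenever $\xi_0=0$. For $\vp^*$ the inequality is strict unless $\xi=0$. For the broken solution with break $c_1$, it holds whenever $\xi_0\ge0$.
\end{proposition}

Let $\av{\cdot}$ denote the mean in $x$. Expand $(1+\xi\cdot u_\vp)^{-2}$ in powers of the part that depends on $x$. Since $\vp_1,\vp_2\ge0$, the mean of each term is largest when the phases of $\xi$ are such that
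$$\ell:=1+\xi\cdot u_\vp=1+\xi_0\vp_0-\xi_1\vp_1\cos x-\xi_2\vp_2\cos2x,\qquad\xi_1,\xi_2\ge0 .$$
We assume this form from now on.

\subsection{Means over a circle}
Let $\vp\in\mathbb S^2$ with $\vp_1,\vp_2>0$, and let $\eta_1,\eta_2\ge0$ with $|\eta|^2=\eta_1^2+\eta_2^2<1$. Put $b_k=\eta_k\vp_k$, $l=1-b_1\cos x-b_2\cos2x$, and
$$F_k=\av{\frac{b_k\cos kx}l},\qquad\Sigma=\av{\frac{(2\vp_2\eta_1\sin x-\vp_1\eta_2\sin2x)^2}{l^2}}.$$

\begin{lemma}\label{circ}
\begin{enumerate}
\item[(a)] $F_k\ge b_k^2/2$.
\item[(b)] $\Sigma\ge\frac{8\sigma}{5+6\sigma}\eta_1^2$ and $\sigma\big((1-\sigma)b_1^2+\vp_1^2b_2^2\big)\le\frac58N\Sigma$.
\item[(c)] $2\sigma|\vp_0|F_1\le\sqrt{1-\sigma}\,N\Sigma$.
\item[(d)] If $\vp_0=0$, then $\frac{\vp_1}{\vp_2}F_2-\frac{\vp_2}{\vp_1}F_1\le|\eta|^2/(\vp_1\sqrt N)$.
\item[(e)] The function $f=\cos2x+b_2-\frac12$ satisfies $\av{l(1-l)f}\ge0$ and $\av{l^2f^2}\le\frac78$. Also $\av{l^2\cos^22x}\le\frac78$.
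\end{enumerate}
\end{lemma}

\begin{proof}
All terms of the power series of $F_k$ in $b_1,b_2$ are nonnegative, which gives (a). Direct computation gives (e):
\begin{gather*}
\av{l(1-l)f}=\tfrac14b_2^2+\tfrac12b_2(1-b_1^2-b_2^2),\qquad\av{l^2\cos^22x}=\tfrac12+\tfrac14b_1^2+\tfrac38b_2^2,\\
\av{l^2f^2}=\tfrac34+\tfrac18b_1^2-\tfrac12b_2^2(1-b_1^2+b_2-b_2^2).
\end{gather*}

For (b), let $d_k=2\av{l^2\sin^2kx}$. Then
$$d_1=1+b_2+\tfrac12b_2^2+\tfrac14b_1^2\le\tfrac54+\tfrac32\sigma,\qquad d_2=1+\tfrac12b_1^2+\tfrac14b_2^2\le\tfrac32-\tfrac14\sigma .$$
The Cauchy--Schwarz inequality gives $4\sigma\eta_1^2\le2d_1\Sigma$ and $\vp_1^2\eta_2^2\le2d_2\Sigma$. This proves the first claim, and it bounds the left side of the second by $\frac12\big((1-\sigma)\vp_1^2d_1+4\sigma^2d_2\big)\Sigma$. To finish, use $(1-\sigma)d_1\le\frac54+\frac\sigma4$, $\sigma d_2\le\frac14+\sigma$ and $\vp_1^2\le1-\sigma$.

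For (c) and (d) we compute the means exactly. There are $r\in[0,1)$ and $z\ge0$ with $(b_1,b_2)=(2r,2z)/(1+r^2+2z)$. Put $\theta=(1+4z)^{-1/2}$ and $\zeta=\cos x-r+i\theta^{-1}\sin x$, so that $l=|\zeta|^2/(1+r^2+2z)$. The ellipse $\zeta$ winds once around $0$. Hence $\av{\operatorname{Im}(\zeta_x/\zeta)}=1$, and $1/\zeta$ has only negative frequencies, so $\av{\zeta^{-1}}=\av{\zeta^{-2}}=0$. These facts give $\av{|\zeta|^{-2}}=\theta/(1-r^2)$ and, with $s_k=b_k\sin(kx)/l$,
$$F_1=\frac{2\theta r^2}{1-r^2},\qquad F_2=zF_1+D,\qquad\av{s_1^2}=\theta^2F_1,$$
where
$$D=\theta(1+2z)-1=\frac{8z^2\theta^3}{(1+\theta)^2}\ge2z^2\theta^3.$$
Integration by parts gives $\av{s_k(s_1+2s_2)}=kF_k$, which determines $\av{s_1s_2}$ and $\av{s_2^2}$. With $\tau=\sigma/\vp_1^2$, we obtain
$$\tau\Sigma=4\theta^2(\tau-z)^2F_1+D\ge\frac{2\theta}{1+4z}\Big(\frac{4r^2(\tau-z)^2}{1-r^2}+z^2\Big)\ge\frac{2\theta\tau^2}{1+4\tau}\cdot\frac{4r^2}{1+3r^2}.$$
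For the last step, minimize the bracket if $z\le\tau$, and keep only $z^2$ if $z\ge\tau$. Thus $N\Sigma\ge2\sigma F_1\frac{1-r^2}{1+r^2}$. Moreover,
$$\Big(\frac{2r}{1+r^2}\Big)^2=\frac{b_1^2}{(1-b_2)^2}\le\frac{\vp_1^2(1-\eta_2^2)}{(1-\eta_2\vp_2)^2}\le\frac{\vp_1^2}{1-\sigma},$$
so $\frac{1-r^2}{1+r^2}\ge|\vp_0|/\sqrt{1-\sigma}$. This proves (c).

Finally let $\vp_0=0$. Then
$$0\le(1+r^2+2z)^2(1-|\eta|^2)=(1-r^2)^2-4(1-r^2)(z-\tau)-4(z-\tau)^2/\tau,$$
and therefore
\begin{equation}\label{zb}
z-\tau\le\frac{(1-r^2)\vp_2}{2(1+\vp_2)}.
\end{equation}
In particular $b:=2z/(1+2z)\le\vp_2$. The same argument applies to the same $b_1,b_2$ at the point $(0,\sqrt{1-|\eta|^2\sigma},|\eta|\vp_2)$, so in fact $b\le|\eta|\vp_2$. By convexity,
$$D=(1-b^2)^{-1/2}-1\le|\eta|^2(1/\vp_1-1).$$
Also $r\le b_1+b_2\le|\eta|$, and $\theta\le\vp_1/\sqrt N$ when $z\ge\tau$. By \eqref{zb}, the left side of (d) is
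$$\frac{(z-\tau)F_1+D}{\sqrt\tau}\le\Big(\frac{1-\vp_2}{\sqrt N}+\frac{\vp_2}{1+\vp_1}\Big)|\eta|^2.$$
Both denominators on the right are at least $\vp_1\sqrt N$, which proves (d).
\end{proof}

\subsection{A differential inequality}
Consider a smooth piece of one of our curves, leaving aside the limit curve of Proposition \ref{inner}. It has $\kappa\ge0$. By \eqref{wb} and the sign of $w_2$ at the ends, $w_2>0$. Put
$$n=w/\sqrt U,\qquad G=\big((k^2-N)\vp_k\big)_{k=0,1,2},\qquad h=V/U,$$
so that $\vp''=G-U\vp$ and $N'=2G\cdot\vp'$. Let $C=(\xi_0,-\xi_1\cos x,-\xi_2\cos2x)$, so that $\ell=1+C\cdot\vp$. Set
$$F=\av{\log\ell},\qquad P=\av{C/\ell},\qquad I=V\av{1-\rho^2}+(hF')'.$$
For $\kappa=0$ we have $h=2$, and $I$ is the integrand in the classical proof that M\"obius transformations decrease the area of a minimal surface (see \cite{EI1,E}).

We use the notation of the previous subsection with $A=1+\xi_0\vp_0$ and $\eta_k=\xi_k/A$. Then $\ell=Al$, $F'=P\cdot\vp'$ and $P=(\xi_0\av{1/\ell},-F_1/\vp_1,-F_2/\vp_2)$. Decomposing $\xi$ in an orthonormal frame adapted to $u_\vp$ gives
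$$\av{1-\rho^2}=2P\cdot\vp+\av{\frac{\ell_x^2}{N\ell^2}+\frac{\ell_y^2}{U\ell^2}+\frac{(C\cdot n)^2}{\ell^2}}+\frac\Sigma N .$$
Here $\av{\ell_x^2/\ell^2}=\av{\ell_{xx}/\ell}=-P\cdot(G+N\vp)$ and $\av{\ell_y^2/\ell^2}=P\cdot(G-U\vp)-F''$. Since $h'=\kappa N'/U^2$, it follows that
\begin{equation}\label{I}
I=\frac VN\Sigma+V\av{\frac{(C\cdot n)^2}{\ell^2}}-Y\cdot P,\qquad Y=\frac{\kappa^2}{UN}G+\frac{2\kappa}U(G\cdot n)\,n .
\end{equation}
Equivalently $Y=\frac\kappa U\big(\frac VNG-\frac{N'}U\vp'\big)$, so $Y_0=(\kappa\vp_0'/U)'$.

Put $\chi=3\vp_1^2\vp_2/n_2$ and $Z=G-\chi n$. Using $n\cdot\vp=0$, we find
$$Z=\Big(-N\vp_0-3\vp_1^2\vp_2\frac{w_0}{w_2},\ \ \vp_1\Big(\vp_0^2+3\vp_0\vp_2\frac{w_0}{w_2}\Big),\ \ 4\vp_0^2\vp_2\Big).$$
Then $Y=\Gamma n+\frac{\kappa^2}{UN}Z$, where $\Gamma=\frac\kappa{UN}(\kappa\chi+2N\,G\cdot n)$. By \eqref{wb}, $G\cdot w=\vp_1w_1+4\vp_2w_2\ge0$, so $\Gamma\ge0$. Define
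$$\psi=\frac{C\cdot n}\ell-\frac\Gamma{2V}(1-l).$$

\begin{lemma}\label{point}
Suppose that $\xi_0=0$, or that $\xi_0>0$ and we are on the piece $[0,c]$ of a broken solution. Then
$$I\ge L\Sigma+V\av{\psi^2}-\frac{\xi_0}A\Big(\frac\kappa U\vp_0'\Big)',\qquad\text{with } L>0\ \text{ and }\ L\ge2-\tfrac9{10}\kappa .$$
\end{lemma}

\begin{proof}
We first check that $Z_0\le0$ on $[0,c]$. There $\mu',\nu'\le0$, and
\begin{align*}
2w_2&=\vp_0\vp_1\Big(\frac{|\mu'|}{\mu(1-\mu)}-\frac{|\nu'|}{\nu(\nu-1)}\Big),\\
-2w_0&=3\vp_1\vp_2\Big(\frac{|\mu'|}{(1-\mu)(4-\mu)}-\frac{|\nu'|}{(\nu-1)(4-\nu)}\Big).
\end{align*}
Hence $-\vp_0w_0/w_2\le3\mu\vp_2/(4-\mu)$ and $4\vp_0Z_0\le\mu\big(3\vp_1^2(4-\nu)-N\nu\big)$. This is nonpositive, because $3\vp_1^2\le\nu$ and $4-\nu\le N$.

In both cases of the lemma, $A\ge1$, so Lemma \ref{circ} applies. We have $\av{1/l}\ge1$ and $P\cdot n=\xi_0n_0/A+\av{(1-l)\,C\cdot n/\ell}$. Completing the square in \eqref{I}, we get
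$$I\ge\frac VN\Sigma+V\av{\psi^2}-\frac{\xi_0}AY_0-\frac{\kappa^2}{UN}(R_1+R_2),$$
where
$$R_1=\frac{(\kappa\chi+2N\,G\cdot n)^2}{8UNV}(b_1^2+b_2^2)-\vp_0^2(F_1+4F_2),\qquad R_2=3\vp_2\frac{|w_0|}{w_2}|\vp_0|F_1 .$$

Let $q=\kappa/U=1-N/U$. By convexity, $(\kappa\chi+2N\,G\cdot n)^2\le V(\kappa\chi^2+2N|G|^2)$. By \eqref{wb}, $n_2^2\ge\vp_1^2/N$, so $\chi^2\le9N\vp_1^2\sigma$. Also $|G|^2=9\vp_1^2\sigma+\vp_0^2(N+12\sigma)$. Lemma \ref{circ}(a) and $4\sigma\le N$ give
$$\frac{(1-q)(N+12\sigma)}{4N}(b_1^2+b_2^2)-(F_1+4F_2)\le\frac{2(1-q)\sigma}Nb_1^2 .$$
Combining these bounds with Lemma \ref{circ}(b),
$$R_1\le\Big(\frac{9q}8+\frac{9(1-q)}{4N}\Big)\sigma\big((1-\sigma)b_1^2+\vp_1^2b_2^2\big)\le\frac{45}{64}\,\frac{(2+\kappa)N}U\,\Sigma .$$
For $\kappa>0$, \eqref{wb} gives $\frac{1-\sigma}{w_2^2}\le\frac{1-\sigma}{U-4\sigma}\le\frac{1-N/4}\kappa$. So Lemma \ref{circ}(c) yields $R_2\le\frac{3\sqrt3}2N\sqrt{(1-N/4)/\kappa}\,\Sigma$. We may therefore take
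$$L=2+\frac q{1-q}-\frac{3\sqrt3}2\,q\sqrt{\kappa(1-N/4)}-\frac{45}{64}(2+\kappa)q^2 .$$

Now $\frac{45}{32}q^2\le\frac{45}{128}\frac q{1-q}$ and $\frac{3\sqrt3}2q\sqrt\kappa\le\frac{83}{128}\frac q{1-q}+\frac{216}{83}q(1-q)\kappa$. Thus
$$L\ge2-\kappa\Big(\frac{216}{83}q(1-q)+\frac{45}{64}q^2\Big)\ge2-\frac9{10}\kappa .$$
Since $\kappa\le4q$, this is positive for $q\le\frac12$. For $q\ge\frac12$, the bound $U\le4$ also gives $\kappa(1-N/4)\le4q^2$, whence
$$(1-q)L\ge2-q-(1-q)q^2(6.61+2.82\,q).$$
On $[\frac12,1]$ this polynomial has second derivative greater than $6$. At $q=\frac34$ its value exceeds $0.02$ and its derivative lies in $(0,0.24)$. So it is at least $0.02-0.24^2/12>0$.
\end{proof}

\subsection{Proof of Proposition \ref{mob}}
At an endpoint $\vp_1=0$, so $P_1=0$. Thus $F'=0$ at every endpoint where $\vp_0'=\vp_2'=0$. For the solutions of Proposition \ref{inner} and $\xi_0=0$, we have $F'(T)=-F_2\vp_2'/\vp_2\le0$, and Lemma \ref{point} gives
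$$\frac{\E(\vp)-\E(M_\xi u_\vp)}{2\pi}=\int_0^TI\,dy-hF'(T)\ge0 .$$
The inequality passes to the limit curve.

Now let $\vp$ be a broken solution with $0\le\kappa_-\le\kappa_+$, possibly $\vp^*$. Assume that $\xi_0=0$, or that $\xi_0>0$ and $\kappa_-=0$. At the break, $\vp_1'=-\vp_2w_0$ and $\vp_2'=\vp_1w_0$, while $\vp_0'$ has the one-sided values $-v_\pm$, with $v_\pm=\sqrt{U_\pm-w_0^2}\le2$. Hence
\begin{equation}\label{total}
\frac{\E(\vp)-\E(M_\xi u_\vp)}{2\pi}=\Big[\int_0^cI\,dy+P_0(h_+v_+-h_-v_-)\Big]+\int_c^TI\,dy-B,
\end{equation}
where $P_0$ and
$$B=(h_--h_+)\,w_0\Big(\frac{\vp_1}{\vp_2}F_2-\frac{\vp_2}{\vp_1}F_1\Big)$$
are evaluated at $c$. We estimate the three terms in turn.

\medskip
\noindent\underline{The bracket.} For $\xi_0=0$ it is nonnegative by Lemma \ref{point}. Let $\xi_0>0$, so that $h_-=2$. The function $(1+N/U)\sqrt{U-w_0^2}$ increases with $U\ge N$, and $P_0\ge\xi_0$. After an integration by parts, Lemma \ref{point} bounds the bracket below by
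$$2\xi_0(v_+-v_-)-\kappa_+\xi_0^2\int_0^c\frac{\vp_0'^2}{UA^2}\,dy .$$
Since $v_+^2-v_-^2=\kappa_+$, the first term is at least $\kappa_+\xi_0/2$. The function $\vp_0$ is decreasing, and $|\vp_0'|\le\sqrt{U(1-\vp_0^2)}\le U$. So the integral is at most $\int_0^1(1+\xi_0s)^{-2}ds=1/(1+\xi_0)$, and the bracket is nonnegative again.

\medskip
\noindent\underline{The integral over $[c,T]$.} Write $\kappa,\alpha,\beta$ for $\kappa_-,\alpha_-,\beta_-$. We claim that
\begin{equation}\label{right}
I\ge\Big(2-\frac9{10}\kappa\Big)\frac{8\sigma}{5+6\sigma}\,\xi_1^2+\frac27Vn_2^2\,\xi_2^2 .
\end{equation}
If $\xi_0=0$, Lemma \ref{circ}(e) and $\Gamma\ge0$ give $-\av{\psi\,lf}\ge n_2\xi_2/2$. Hence $\av{\psi^2}\ge\frac27n_2^2\xi_2^2$, and \eqref{right} follows from Lemmas \ref{kap}, \ref{circ}(b) and \ref{point}. If $\xi_0>0$, then $Y=0$ in \eqref{I}, and $\ell$ is smaller than it is for $\xi_0=0$. So the bound for $\Sigma$ persists, and the other term is bounded by testing $C\cdot n/\ell$ against $\ell\cos2x$.

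We have $\sigma(T)=1-\alpha/4\ge(3-\kappa)/8$ and $\vp_2''\ge-4\vp_2$. Thus $\sigma(T-s)\ge\frac38(1-\frac\kappa3)\cos^22s$ for $0\le s\le\pi/6$. On this interval
$$\frac{8\sigma}{5+6\sigma}\ge\frac{12}{29}\Big(1-\frac\kappa3\Big)\cos^22s,\qquad\text{and}\qquad\int_0^{\pi/6}\cos^22s\,ds>0.37 .$$
Next, $w_2'=\vp_0\vp_1\le0$, so $4w_2^2\ge\alpha(\beta-1)\ge3+2\kappa$. The last inequality says that $(\alpha-2)(\beta-3)\ge-1$, which holds for $1<\alpha<\beta<4$. Therefore $Vn_2^2=2w_2^2-\kappa n_2^2\ge\frac32$. With \eqref{len}, we conclude that
\begin{equation}\label{gain}
\int_c^TI\,dy\ge\frac3{10}\Big(1-\frac{9\kappa}{20}\Big)\Big(1-\frac\kappa3\Big)\xi_1^2+\frac\pi{14}\,\xi_2^2 .
\end{equation}

\medskip
\noindent\underline{The term $B$.} At the break write $U=U_-$ and $\delta=\kappa_+-\kappa_-$. There $3\sigma=N-1$, $3\vp_1^2=4-N$ and $w_1^2=\sigma v_\pm^2$. Using $J_+>0$, we get
$$w_0^2\le\frac{(N-1)(4-U-\delta)}{5-N},\qquad 0\le h_--h_+=\frac{N\delta}{U(U+\delta)}\le\frac{N\sqrt\delta}{2U^{3/2}} .$$
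Since $\sqrt{\delta(4-U-\delta)}\le(4-U)/2$, Lemma \ref{circ}(d) gives
$$B\le\frac{\sqrt3}4\cdot\frac{\sqrt{N-1}}N\cdot\sqrt{\frac{4-N}{5-N}}\cdot\frac{4-U}{4-N}\Big(\frac NU\Big)^{3/2}(\xi_1^2+\xi_2^2)\le\frac3{16}\,e^{-6\kappa/5}(\xi_1^2+\xi_2^2).$$
For the exponential factor, integrate $\frac1{4-s}+\frac3{2s}\ge\frac65$ from $N$ to $U=N+\kappa$.

\medskip
It remains to compare this with \eqref{gain}. We have $\frac\pi{14}>\frac3{16}$, and
$$\frac3{10}\Big(1-\frac{9\kappa}{20}\Big)\Big(1-\frac\kappa3\Big)>\frac3{16}\,e^{-6\kappa/5}\qquad\text{for }0\le\kappa\le\frac74 .$$
Indeed, the quotient of the two sides is log-concave, so only the endpoints need checking. At $7/4$ the left side exceeds $0.026$ and the right side is below $0.023$. By Lemma \ref{kap}, \eqref{total} is nonnegative, and it is positive if $(\xi_1,\xi_2)\ne0$. \qed

\subsection{Proof of Theorem \ref{main} for $a>a_0$}
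Let $g$ be conformal to $g_a$, and let $\{y=c\}$ be balanced. After the isometry $y\mapsto T-y$, if needed, we have $c\ge T/2$. We apply Proposition \ref{red}(iii) with $H=\{\xi_0=0\}$.

If $c\le c_1$, use $u_\vp$ for the curve of Section 3 with $\vp_0(c)=0$. If $c>c_1$, let $\vp$ be the broken solution with break $c_1$ and use $M_{te_0}u_\vp$, where $e_0$ is the first basis vector and $t=-\vp_0(c)\in(0,1)$. The first coordinate of this map vanishes exactly on $\{y=c\}$. For $\xi'\in H$, the composition $M_{\xi'}M_{te_0}$ has the same conformal factor as $M_\xi$ with $\xi=te_0+\sqrt{1-t^2}\,\xi'$.

In all cases Proposition \ref{mob} gives $\bar\lambda_1(g)\le\E(\vp)\le\E^*$. Equality requires $c=c_0$ and $\xi=0$, and then $g$ is proportional to $V_ag_a$. By Subsection \ref{per}, this metric attains $\E^*$. \qed

\section{Liouville metrics: case $a\le a_0$}

The notation of Sections 3 and 4 is not used here. As $m$ increases, $m'K(m)$ decreases. So in \eqref{param}, $k$ and $\lambda$ decrease, while $\omega$ increases from $1$ to infinity. Since $a\le a_0$, we have $k\le\frac12$. Also $\lambda k=\omega m'$. Hence $\omega<\lambda$ on an interval $[0,m_1)$, to which we restrict $m$.

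\subsection{A family of harmonic maps of the plane}
Put $s_0=km/(k'm')$, so that $1-s_0^2=(1-\omega^2/\lambda^2)/k'^2>0$. Let
$$s(x)=s_0\cn(\omega x,m),\qquad e(x)=\omega^2\dn^2(\omega x,m)=\lambda^2(k^2+k'^2s^2),$$
so that $s'^2=e\,(s_0^2-s^2)$. Let $t=\lambda y+K(k)$; Jacobi functions of $t$ have modulus $k$. Define $v:\K\to\mathbb S^2$ and a phase $\theta$ by
$$v=\big(\sqrt{k^2+k'^2s^2}\,\sn t,\ s\cn t,\ \sqrt{1-s^2}\,\dn t\big),\qquad\theta(x)=\int_0^x\frac{j\,dx}{1-s^2},$$
where $j=\lambda\sqrt{1-s_0^2}$. Put $p=\theta(\pi)/\pi$ and $J=k^2\cn^2t+k'^2s^2$. Direct computation gives
\begin{equation}\label{v}
\begin{gathered}
v_x\cdot v_y=0,\qquad|v_y|^2=\lambda^2J,\qquad|v_x|^2=\lambda^2J\,\frac{s_0^2-s^2}{1-s^2},\\
\dn^2t=J+k'^2(1-s^2).
\end{gathered}
\end{equation}
So the map $\tilde u=(v_0,v_1,v_2e^{i\theta})$ from $\mathbb R^2$ to $\mathbb S^3$ has energy density
$$V=2\lambda^2J+k'^2j^2=2e+2\lambda^2\dn^2t-\lambda^2-\omega^2 .$$

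The operator $-\partial_x^2-\partial_y^2-V$ is the sum of the Lam\'e operators
$$H_x=-\partial_x^2-2e-\lambda^2+\omega^2,\qquad H_y=-\partial_y^2+2\lambda^2k^2\sn^2t .$$
The functions $\sn t$, $\cn t$, $\dn t$ are eigenfunctions of $H_y$, with eigenvalues $\lambda^2(1+k^2)$, $\lambda^2$, $\lambda^2k^2$. The functions $\dn(\omega x,m)$, $\cn(\omega x,m)$, $\sqrt{1-s^2}\,e^{i\theta}$ are eigenfunctions of $H_x$, with the opposite eigenvalues. Thus $\tilde u$ is harmonic.

Suppose that $p=2$, so that $\tilde u$ descends to $\K$. Functions on $\K$ are spanned by two kinds of products: $\pi$-periodic in $x$ and even in $y$, or $\pi$-antiperiodic in $x$ and odd in $y$. Counting zeros, we see that the first two periodic eigenvalues of $H_x$ are $-\lambda^2(1+k^2)$ and $-\lambda^2k^2$, and that the first two even eigenvalues of $H_y$ are $\lambda^2k^2$ and $\lambda^2(1+k^2)$. The lowest antiperiodic eigenvalue of $H_x$ and the lowest odd eigenvalue of $H_y$ belong to the functions $\cn$, and equal $-\lambda^2$ and $\lambda^2$. So there is exactly one negative eigenvalue on $\K$, and \eqref{low} applies.

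\subsection{Monotonicity of the period}
Let
$$\mathcal S=\int_\K V,\qquad\mathcal J=\int_\K v_2^2\theta',\qquad\mathcal M=\int_\K v_2^2 .$$
Then $\int_\K v_2^2\theta'^2=p\mathcal J$, so $\mathcal J\le p\mathcal M$ by the Cauchy--Schwarz inequality. A dot denotes $d/dm$. The first variation formula for $\tilde u$ on $[0,\pi]\times[0,a]$ gives $\dot{\mathcal S}=2\mathcal J\dot p$.

\begin{lemma}\label{period}
On $(0,m_1)$ we have $\dot p<0$, $\dot{\mathcal M}<0$ and $\dot{\mathcal J}<\mathcal M\dot p$.
\end{lemma}

\begin{proof}
Let $e_1=\omega^2m'^2$, $e_2=\omega^2$ and $\bar e=\omega^2E(m)/K(m)$ be the minimum, maximum and mean of $e$. Put $z=\lambda^2$ and $Q(z)=z(z-e_1)(z-e_2)$. Then $e'^2=-4Q(e)$, and
\begin{equation}\label{pJM}
p=\av{\frac{\sqrt Q}{z-e}},\qquad\mathcal J=\mathcal N\,\frac{\sqrt Q}z,\qquad\mathcal M=\mathcal N\,\frac{z-\bar e}z,
\end{equation}
with $\mathcal N=\pi aE(k)/(k'^2K(k))$. As functions of $k$, $E(k)/k'$ increases and $k'K(k)$ decreases. Hence $\dot{\mathcal N}<0$.

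Let $b=(\bar e-e_1)(e_2-\bar e)/(me_1)>0$. The standard formulas for the derivatives of $K$ and $E$ give
$$\dot e_i=\frac{2be_i}{e_i-\bar e},\qquad\dot{\bar e}=\frac{\dot e_1+\dot e_2}2-b=\frac{\bar e^2-e_1e_2}{me_1}.$$
The last expression is nonnegative because $e(x)e(x+\frac\pi2)=e_1e_2$. Since $\dot z<0$, we get $\dot{\mathcal M}<0$.

Regard $p$ as a function of $z$ and $m$. The derivative of $e'/(z-e)$ has mean zero, which gives $\partial_zp=(z-\bar e)/(2\sqrt Q)$. Next, $\partial_mp=-bz/\sqrt Q$, because both sides have the same $z$-derivative and vanish at $z=\infty$. Thus
$$2\sqrt Q\,\dot p=(z-\bar e)\dot z-2bz<0 .$$
Finally,
\begin{multline*}
2z\sqrt Q\Big(\frac d{dm}\frac{\sqrt Q}z-\frac{z-\bar e}z\,\dot p\Big)=\big(z^2-e_1e_2-(z-\bar e)^2\big)\dot z\\
-z\big(2(z-e_2)\dot{\bar e}+(e_2-e_1)\dot e_2-2b(e_2-\bar e)\big).
\end{multline*}
This is nonpositive, since $(z-\bar e)^2\le z(z-e_1)\le z^2-e_1e_2$ and $\dot e_2\ge2b$. Together with $\dot{\mathcal N}<0$, it gives the last claim.
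\end{proof}

At $m=0$ we have $p=1/k\ge2$, with equality exactly when $a=a_0$. As $m\to m_1$, we have $s_0\to1$ and $\lambda/\omega\to1$, so $\theta'$ concentrates at the points of $\pi\mathbb Z$, with mass $\pi$ at each. Hence $p\to1$. By Lemma \ref{period}, there is a unique $m_0$ with $p=2$. By \eqref{pJM}, this condition is \eqref{closing}.

\subsection{The test maps}
Define $u_m=(v_0,v_1,v_2e^{i\Theta}):\K\to\mathbb S^3$ by
$$\Theta=2\theta/p\quad\text{if }m\le m_0,\qquad\Theta=\theta+\delta x\ \text{ with }\delta=2-p\quad\text{if }m\ge m_0 .$$
In the first case $\E(u_m)=\mathcal S+(4/p-p)\mathcal J$, with derivative $(1-4/p^2)(\mathcal J\dot p-p\dot{\mathcal J})$. In the second case $\E(u_m)=\mathcal S+2\delta\mathcal J+\delta^2\mathcal M$, with derivative $2\delta(\dot{\mathcal J}-\mathcal M\dot p)+\delta^2\dot{\mathcal M}$. By Lemma \ref{period} and $\mathcal J\le p\mathcal M$, the first derivative is positive on $(0,m_0)$ and the second is negative on $(m_0,m_1)$. Hence
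\begin{equation}\label{peak}
\E(u_m)<\E(u_{m_0})\qquad\text{for }m\ne m_0 .
\end{equation}

\begin{proposition}\label{mob2}
If $\xi\ne0$ lies in the plane $H$ of the first two coordinates, then $\E(M_\xi u_m)<\E(u_m)$.
\end{proposition}

\begin{proof}
Let $f=\xi\cdot u_m/|\xi|$. This function changes sign under $y\mapsto y+a/2$. For a weight $W$ invariant under that translation,
$$\int W\rho^2=(1-|\xi|^2)\sum_{n\ge0}(2n+1)|\xi|^{2n}\int Wf^{2n}.$$
So it suffices to prove, for $W=|du_m|^2$ and all $n\ge1$, that
\begin{equation}\label{mom}
(2n+1)\int Wf^{2n}\le(2n-1)\int Wf^{2n-2},
\end{equation}
with strict inequality for $n=1$. In the two cases, $|du_m|^2$ equals
$$\frac4{p^2}V+\Big(1-\frac4{p^2}\Big)|dv|^2\qquad\text{and}\qquad V+\big(2\delta j+\delta^2(1-s^2)\big)\dn^2t .$$
By \eqref{v}, it is a positive multiple of $V$ plus weights of the forms $\chi J$ and $(1-s^2)\chi$, where $\chi$ is a smooth, nonnegative, nonincreasing function of $s^2$. We treat these weights separately. Note that $I_n=\int_0^af^{2n}dy$ is a polynomial in $s^2$ of degree at most $n$, with nonnegative coefficients.

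Multiply $-f_{xx}-f_{yy}=Vf$ by $\chi f^{2n-1}$ and integrate. We have $\chi_x(I_n)_x\le0$, and \eqref{v} gives $|df|^2\le\lambda^2J(1-f^2)$. Therefore
$$\int\chi Vf^{2n}\le(2n-1)\lambda^2\int\chi J\,(f^{2n-2}-f^{2n}).$$
Since $V>2\lambda^2J$, this proves \eqref{mom} for $W=\chi J$. With $\chi=1$ it proves \eqref{mom} for $W=V$, strictly when $n=1$.

Now let $W=(1-s^2)\chi$. For fixed $x$, write $f=r\cos(\phi-\phi_0)$, where $\phi$ is the Jacobi amplitude of $t$ and $r^2\le k^2+k'^2s^2\le1-\frac34(1-s^2)$. The density $\Omega=dt/d\phi=(1-k^2\sin^2\phi)^{-1/2}$ satisfies $\Omega''\ge-(k/k')^2\Omega\ge-\Omega$. Two integrations by parts in $\phi$ then give
$$(2n+1)I_n\le2n\Big(1-\frac34(1-s^2)\Big)I_{n-1}.$$
It remains to show that, for $i\le n-1$, the mean of $1-s^2$ with respect to $s^{2i}W\,dx$ is at least $\frac2{3n}$.

Write $s=s_0\cos\vartheta$, with $\vartheta$ the amplitude of $\omega x$. Then $\chi\,dx=\chi e^{-1/2}d\vartheta$ has a density that is nonincreasing in $s^2$. By Chebyshev's inequality we may replace it by $d\vartheta$. With respect to $\cos^{2i}\vartheta\,d\vartheta$, the mean of $\sin^2\vartheta$ is $d=\frac1{2i+2}\le\frac12$, and the mean of $\sin^4\vartheta$ is at least $\frac32d^2$. Put $1-s^2=\varepsilon+(1-\varepsilon)\sin^2\vartheta$, and compare the coefficients of $\varepsilon^2$, $\varepsilon(1-\varepsilon)$ and $(1-\varepsilon)^2$. This shows that the mean of $(1-s^2)^2$ is at least $\frac43d$ times the mean of $1-s^2$. As $\frac43d\ge\frac2{3n}$, the proof is complete.
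\end{proof}

\begin{proof}[End of the proof of Theorems \ref{main} and \ref{mono}]
Let $a\le a_0$, let $g$ be conformal to $g_a$, and translate as in Proposition \ref{red}(ii). The coordinate $v_2\sin\Theta$ of $u_m$ vanishes at $x=0$ and $x=\pi/2$. The coordinate $v_2\cos\Theta$ vanishes at $x=\pm c(m)$, where $\Theta(c(m))=\pi/2$. We have $c(0)=\pi/4$. As $m\to m_1$, $\Theta(x)\to\pi/2+x$ on $(0,\pi)$, so $c(m)\to0$. Thus $\{x=\pm c(m)\}$ is balanced for some $m$. Propositions \ref{red} and \ref{mob2} and inequality \eqref{peak} give
$$\bar\lambda_1(g)\le\E(M_\xi u_m)\le\E(u_m)\le\E(u_{m_0})=\int_\K V_a=\bar\lambda_1(V_ag_a).$$
Equality requires $\xi=0$ and $m=m_0$, and then $g$ is proportional to $V_ag_a$. Since $\dn^2$ has mean $E/K$, the integral has the stated value. This proves Theorem \ref{main}.

The function $\Lambda$ is continuous, because stretching the $y$ direction by a factor close to $1$ changes all Rayleigh quotients by factors close to $1$. For $a\ne a_0$, the harmonic map $u$ with $|du|^2=V_a$ depends smoothly on $a$. As for tori in \cite{Mo}, the first variation formula gives
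$$a\Lambda'(a)=\int_\K\big(|u_x|^2-|u_y|^2\big).$$
Thus $\Lambda'(a)=\pi(\lambda^2-\omega^2)>0$ for $a<a_0$, and $\Lambda'(a)=-\pi\kappa<0$ for $a>a_0$. In particular $V_{a_0}g_{a_0}$ is the only global maximizer.

Finally, El Soufi and Ilias \cite{EI1,EI2} proved that an extremal metric on $\K$ maximizes $\bar\lambda_1$ in its conformal class and is invariant under the isometries of every metric in that class (see \cite[Section 2]{EGJ}). For $a<a_0$, the function $V_a$ is not invariant under translations in $x$. For $a>a_0$ it is not invariant under $y\mapsto a/2-y$, since $V_a(a/2)-V_a(0)=2(\beta-\alpha)$. Hence every extremal metric is $V_{a_0}g_{a_0}$, up to isometries and dilatations. This applies to $g_0$, which is extremal by \cite{JNP}.
\end{proof}

\end{document}
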